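\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\PS}{\mathcal P_S}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The quenched large deviation principle for a network of\\ Hopfield neurons with correlated synaptic weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider noisy Hopfield neurons coupled by centered Gaussian weights, which may be independent or have stationary correlations. We prove that, for almost every realization of the weights, the empirical measure satisfies a full large deviation principle, for every time horizon and every coupling strength. The rate function is deterministic and is a limit of variational formulas of Parisi type. In general it differs from the known annealed rate function. The problem amounts to computing the free energy of a non-convex spin glass. Our main tool is a general inequality: when the averaged law of the configuration is prescribed, the free energy of a Gaussian Hamiltonian is a concave function of its covariance.
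\end{abstract}

\noindent{\em AMS Subject Classification:} 60F10, 60K35, 60G15, 82B44, 82C44, 92B20

\section{Introduction}

The mean-field equations of a randomly connected network of Hopfield neurons were found by Sompolinsky, Crisanti and Sommers \cite{SCS}. Their mathematical theory has been built on large deviations. Ben Arous and Guionnet \cite{BAG,Gu} treated asymmetric spin glass dynamics, Moynot and Samuelides \cite{MS} neural networks in discrete time, and Cabana and Touboul \cite{CT} networks with several populations. Faugeras, MacLaurin and Tanr\'e \cite{FMT} obtained a large deviation principle (LDP) in continuous time for Gaussian weights with stationary correlations. For non-Gaussian weights and a recent survey see \cite{DLZ,To}.

These LDPs are \emph{annealed}: they concern the law averaged over the weights. A given network has only one set of weights, so the probability that its noise produces an atypical activity is a \emph{quenched} quantity. The Borel--Cantelli lemma turns the annealed LDP into a quenched upper bound \cite{BAG,FMT}, which suffices for the law of large numbers. This bound is not sharp, because the annealed law can realize a rare event by changing the weights. To our knowledge no quenched LDP has been proved, even for independent weights.

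We prove the quenched LDP for a class of weights containing those of \cite{FMT}, with no smallness condition. The difficulty is that the quenched probability of a set of trajectories is the partition function of a spin glass whose spins are the paths of the neurons. Its interaction involves the product of two different overlaps, as in a bipartite model, so the convexity behind the usual proofs of the Parisi formula is absent. Its Hamiltonian is also quadratic in the weights rather than Gaussian.

For non-convex Gaussian models, Mourrat \cite{Mo1,Mo2} proved a one-sided bound on the free energy, and Chen and Mourrat \cite{CM} related its possible limits to critical values of an explicit functional. Chen, Issa and Mourrat \cite{CIM} closed the gap for multi-species models with centered Ising spins, through a convexity property of the one-spin functional. (See also the recent work \cite{Hop} on the equilibrium Hopfield model.) We follow their scheme. The required property fails for general spins, and our spins have no symmetry. The new point is that it holds for \emph{every} finite spin space once the empirical distribution of the spins is prescribed. This follows from Proposition~\ref{prop:conc}, which we prove with a real form of H\"ormander's $L^2$ estimate \cite{Ho,De}.

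\section{Outline of model and main result}

Fix $T,\sigma>0$, a Lipschitz function $b$ and a bounded Lipschitz function $f$ on $\R$. The network is
\begin{equation}\label{eq:net}
dV^i_t=\Big(b(V^i_t)+\sum_jJ_N^{ij}f(V^j_t)\Big)dt+\sigma\,dB^i_t,\qquad V^i_0=0,\quad i\in\Z/N\Z,
\end{equation}
where the $B^i$ are independent Brownian motions. The weights are centered, jointly Gaussian and independent of $B$, with
\[
\E\,J_N^{ij}J_N^{kl}=N^{-1}c_N(k-i,l-j).
\]
We assume that there is a continuous function $\tilde c$ on the two-dimensional torus such that the discrete Fourier transform of $c_N$ satisfies
\begin{equation}\label{eq:spec}
\max_{k,l}\big|\tilde c_N(k,l)-\tilde c(2\pi k/N,2\pi l/N)\big|\to0 .
\end{equation}
This holds for independent weights and for the summable covariances of \cite{FMT}.

Let $\T=C([0,T],\R)$, and let $\PS$ be the space of shift invariant probability measures on $\T^\Z$ with the weak topology. For $u\in\T^N$, the empirical measure $\hat\mu_N(u)\in\PS$ is the uniform measure on the $N$ shifts of the periodic extension of $u$. The quenched law $\Pi^N(J_N)$ is the law of $\hat\mu_N(V)$ given $J_N$. We metrize $\PS$ by $D(\nu,\nu')=\sum_{j\ge1}2^{-j}|\int\varphi_j\,d(\nu-\nu')|$. Here $(\varphi_j)$ is a convergence determining family of Lipschitz functions of finitely many coordinates, normalized so that $|\varphi_j|\le1$ and
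\begin{equation}\label{eq:D}
D(\hat\mu_N(u),\hat\mu_N(v))\le N^{-1}\sum_i\|u^i-v^i\|_\infty\wedge1 .
\end{equation}

\paragraph{A spin glass with a finite alphabet.}
Let $\A$ be a finite set, $F,W:\A\to\R^d$ two maps, and $\Gamma$ a centered Gaussian $d\times d$ matrix with independent copies $\Gamma_{ij}$. For $\tau\in\A^M$, with empirical distribution (or type) $\mu_\tau$, put
\begin{equation}\label{eq:H}
r_i(\tau)=W(\tau_i)-\frac1{\sqrt M}\sum_{j=1}^M\Gamma_{ij}F(\tau_j),\qquad
\cH_M(\tau)=-\frac12\sum_{i=1}^M|r_i(\tau)|^2,\qquad
Z_M(\mu)=\sum_{\mu_\tau=\mu}e^{\cH_M(\tau)} .
\end{equation}
Write $X\cdot Y=\tr XY^\top$ for matrices, and set
\[
\cS(X)=\E\,\Gamma X\Gamma^\top,\qquad \cS^*(X)=\E\,\Gamma^\top X\Gamma,\qquad Q(\mu)=\sum_a\mu(a)F(a)F(a)^\top.
\]
A \emph{path} is a bounded map from $[0,1)$ to the positive semidefinite $d\times d$ matrices which is nondecreasing for the order $\preceq$ of symmetric matrices. It is a \emph{$K$-step path} if it takes a constant value $p_l$ on each interval $[l/K,(l+1)/K)$. We denote by $p^K$ the $K$-step path obtained by averaging $p$ on these intervals, and by $\|p\|$ the $L^2$ norm.

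Let $Q$ be of the form $Q(\mu)$, let $p\preceq Q$ and $q$ be $K$-step paths, and let $\lambda\in\R^\A$. Take independent centered Gaussian vectors $\xi_l,z_l$ ($0\le l<K$) and $\xi'$, with covariances $\cS(p_l-p_{l-1})$, $q_l-q_{l-1}$ and $\cS(Q-p_{K-1})$, where $p_{-1}=q_{-1}=0$. With $\xi=\sum\xi_l$ and $z=\sum z_l$, define
\begin{gather}
X_{K-1}=\log\sum_{a\in\A}e^{\lambda(a)+z\cdot F(a)-\frac12F(a)\cdot q_{K-1}F(a)}\;\E_{\xi'}\,e^{-\frac12|W(a)-\xi-\xi'|^2},\label{eq:X}\\
X_{l-1}=m_l^{-1}\log\E_l\,e^{m_lX_l},\qquad m_l=l/K,\quad 1\le l<K,\label{eq:rec}
\end{gather}
where $\E_l$ integrates $(\xi_l,z_l)$. Put $\psi(Q,p,q,\lambda)=\E X_0$. This number is unchanged when the partition is refined, and it extends by continuity to all paths (Lemma~\ref{lem:psi}). For $\mu$ in the set $\mathcal P_+(\A)$ of probability vectors with full support, define
\begin{equation}\label{eq:Sigma}
\cF(\mu,p,q)=\inf_\lambda\big\{\psi(Q(\mu),p,q,\lambda)-\mu\cdot\lambda\big\}+\frac12\int_0^1p\cdot q,
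\qquad
\Sigma(\mu)=\inf_{p\preceq Q(\mu)}\ \sup_q\ \cF(\mu,p,q).
\end{equation}

\paragraph{The spin glass attached to the network.}
Given integers $L$ and $n$, let $\delta=T/L$ and $d=L^2$. A vector $w=(w^i_k)_{0\le i,k<L}\in\R^d$ defines $L$ elements of $\T$, by linear interpolation of the values
\[
x^i_0=0,\qquad x^i_{k+1}=x^i_k+\delta b(x^i_k)+\sigma\sqrt\delta\,w^i_k
\]
at the times $k\delta$. For a law $\mu$ on $\R^d$, let $\iota_L\mu\in\PS$ be obtained by concatenating independent blocks of $L$ trajectories drawn from $\mu$, and applying a uniform shift in $\{0,\dots,L-1\}$. We take
\[
\A=n^{-2}\Z^d\cap[-n,n)^d,\quad W(w)=w,\quad F(w)=\big(\sigma^{-1}\sqrt\delta f(x^i_k)\big)_{i,k},\quad \Gamma=L^{-1/2}(\mathcal J^{ij})_{0\le i,j<L}\otimes\Id_L ,
\]
where $\mathcal J$ is the stationary Gaussian field on $\Z^2$ with spectral density $\tilde c$. With $\Sigma$ given by \eqref{eq:Sigma} for these data, set
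\[
I_{L,n}(\mu)=L^{-1}\Big(\frac d2\log(2\pi n^4)-\Sigma(\mu)\Big).
\]

\begin{theorem}\label{thm:main}
Assume \eqref{eq:spec}.
\begin{enumerate}[(i)]
\item For almost every realization of $(J_N)_N$, the laws $\Pi^N(J_N)$ satisfy an LDP on $\PS$ with speed $N$ and a deterministic good rate function $I$.
\item The following limits exist, and
\[
I(\nu)=\lim_{k\to\infty}\ \lim_{L\to\infty}\ \lim_{n\to\infty}\ \inf_{\mu\in\mathcal P_+(\A)}\big\{I_{L,n}(\mu)+k\,D(\iota_L\mu,\nu)\big\}.
\]
\item Suppose that the annealed laws satisfy an LDP with rate function $H$, as in \cite{FMT}. Then $H\le I$. If moreover $b=0$, $f$ is nonnegative and nondecreasing, $f(0)>0$ and $\tilde c(0,0)>0$, then $H(\nu)<I(\nu)$ for some $\nu$.
\end{enumerate}
\end{theorem}

The last assertion applies to the logistic network of \cite{FMT}, for every $T$ and $\sigma$. The core of the proof is the following static result.

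\begin{theorem}\label{thm:static}
For any $(\A,F,W,\Gamma)$, any $\mu\in\mathcal P_+(\A)$ and any types $\mu_M\to\mu$,
\[
\lim_{M\to\infty}M^{-1}\E\log Z_M(\mu_M)=\Sigma(\mu).
\]
\end{theorem}

\begin{remark}
The choice $p=0$ in \eqref{eq:Sigma} gives the annealed free energy. The other paths account for the correlations between copies of the network that share their weights.
\end{remark}

\begin{remark}
Replace $(W,F)$ by $(W/\varepsilon,\varepsilon F)$. Up to a function of the type and an error $O(\varepsilon^2M)$, the Hamiltonian becomes $M^{-1/2}\sum_{i,j}W(\tau_i)\cdot\Gamma_{ij}F(\tau_j)$. Hence the free energy of every such bilinear spin glass converges, whether or not it is convex and whether or not its spins are centered.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

After some elementary estimates, we show in Section~\ref{sec:conc} that $\cF$ is concave in $q$. Section~\ref{sec:up} proves the upper bound of Theorem~\ref{thm:static} by interpolation. In Section~\ref{sec:low} a cavity computation bounds the free energy from below by the value of $\cF$ at a point which is critical in $q$. By concavity this value is the supremum over $q$, so the two bounds agree. Sections~\ref{sec:approx} to \ref{sec:ann} return to the network. The results from spin glass theory that we use are stated in Appendix~\ref{app:B} as (B1)--(B4).

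We write $\langle\cdot\rangle$ for Gibbs averages and use upper indices $1,2,\dots$ for independent samples. For example
\[
R^F_{12}=M^{-1}\sum_iF(\tau_i^1)F(\tau_i^2)^\top,\qquad R^r_{12}=M^{-1}\sum_ir_i^1(r_i^2)^\top .
\]
An event has \emph{overwhelming probability} if the probability of its complement is exponentially small in the size of the system.

\subsection{Elementary estimates}

If a centered Gaussian $N\times N$ matrix $J$ has covariance operator at most $v^2/N$, then
\begin{equation}\label{eq:norm}
\mathbb P\big(\|J\|>v(2+t)\big)\le e^{-Nt^2/2}.
\end{equation}
Indeed, adding an independent matrix makes the entries i.i.d.\ with variance $v^2/N$. Thus $\E\|J\|\le2v$, and Gaussian concentration applies. Let $\Xi=1+\|(M^{-1/2}\Gamma_{ij})\|$. Its moments are bounded, and there is $C_0$ such that $\Xi\le C_0$ with overwhelming probability.

\begin{lemma}\label{lem:types}
For any two types, $|\log Z_M(\mu)-\log Z_M(\mu')|\le C\,\Xi^2M|\mu-\mu'|^{1/2}$. For each $\varepsilon>0$, with overwhelming probability, $|\log Z_M(\mu)-\E\log Z_M(\mu)|\le\varepsilon M$ for all types $\mu$.
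\end{lemma}

\begin{proof}
Let $\theta=|\mu-\mu'|_1/2$. Changing $\theta M$ letters sends each configuration of type $\mu$ to one of type $\mu'$, and changes $\cH_M$ by at most $C\Xi^2M\sqrt\theta$. Each image has at most $(e|\A|/\theta)^{\theta M}$ preimages. This proves the first claim. On the convex set $\{\Xi\le C_0\}$, $\log Z_M(\mu)$ is a $C\sqrt M$-Lipschitz function of standard Gaussian variables, and it is always $O(\Xi^2M)$. The second claim follows, since there are polynomially many types.
\end{proof}

We will use one moment bound several times. Suppose that a Gibbs measure is obtained from $\langle\cdot\rangle_0$ by the factor $e^{-|r|^2/2}$. This factor decreases with $|r|$, so $\langle|r|^4\rangle\le\langle|r|^4\rangle_0$. If $r$ is a bounded vector plus a Gaussian field of bounded variance which is independent of $\langle\cdot\rangle_0$, we obtain
\begin{equation}\label{eq:mom}
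\E\langle|r|^4\rangle\le C .
\end{equation}

By (B1), $\psi$ is the expected log-partition function of a Gibbs measure on triples $(\alpha,a,\xi')$, where $\alpha$ is a leaf of a Ruelle cascade carrying fields $\xi(\alpha),z(\alpha)$. For this measure put
\[
\hat\mu=\E\langle\delta_a\rangle,\qquad \hat p_l=K\,\E\big\langle F(a^1)F(a^2)^\top\mathbf 1_{\{\alpha^1\wedge\alpha^2=l\}}\big\rangle .
\]

\begin{lemma}\label{lem:psi}
\begin{enumerate}[(i)]
\item The function $\psi$ is convex in $\lambda$, with gradient $\hat\mu$. Its derivative at $q$ in the direction $q'-q$ is $-\frac12\int\hat p\cdot(q'-q)$.
\item It is Lipschitz in $(Q,p,q,\lambda)$, for the $L^2$ norm on paths, uniformly in $K$.
\item For $\mu\in\mathcal P_+(\A)$, $\psi-\mu\cdot\lambda$ has a minimizer with $|\lambda|\le C(1+\|q\|)/\min_a\mu(a)$.
\item $\Sigma$ is lower semicontinuous on $\mathcal P_+(\A)$.
\end{enumerate}
\end{lemma}

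\begin{proof}
Convexity is that of a log-partition function. Let $r=W(a)-\xi(\alpha)-\xi'$. Gaussian interpolation along a segment of parameters gives
\[
\dot\psi=\E\langle\dot\lambda(a)\rangle+\tfrac12\E\langle(rr^\top-\Id)\cdot\cS(\dot Q)\rangle
-\tfrac12\E\big\langle r^1\cdot\cS(\dot p_{\alpha^1\wedge\alpha^2})r^2+F(a^1)\cdot\dot q_{\alpha^1\wedge\alpha^2}F(a^2)\big\rangle .
\]
This proves (i). It also proves (ii), by \eqref{eq:mom} and because $\alpha^1\wedge\alpha^2$ is uniform. By (ii), $|\psi-\max_a\lambda(a)|\le C(1+\|q\|)$, which gives (iii) after normalizing $\max\lambda=0$. Finally let $\mu_k\to\mu$, with nearly optimal paths $p^{(k)}$. By Helly's theorem, along a subsequence $p^{(k)}\to p\preceq Q(\mu)$ in $L^2$. By (ii) and (iii), $\cF(\mu_k,p^{(k)},q)\to\cF(\mu,p,q)$ for each $q$. This gives (iv).
\end{proof}

\subsection{Concavity in the covariance}\label{sec:conc}

The next proposition is proved in Appendix~\ref{app:A}.

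\begin{proposition}\label{prop:conc}
Let $\pi$ be a probability vector on $\{1,\dots,n\}$ with full support, and let $Y$ be a random vector in $\R^n$ with a log-concave law. Let $g\sim\mathcal N(0,\mathsf C)$ be independent of $Y$. Then
\[
\mathcal V(\mathsf C)=\inf_{\lambda\in\R^n}\Big\{\E\log\sum_{s=1}^ne^{\lambda_s+g_s+Y_s}-\pi\cdot\lambda\Big\}
\]
is concave on the cone of positive semidefinite matrices $\mathsf C$.
\end{proposition}

\begin{corollary}\label{cor:conc}
Fix $Q$, a $K$-step path $p\preceq Q$ and $\mu\in\mathcal P_+(\A)$. The map $q\mapsto\inf_\lambda\{\psi(Q,p,q,\lambda)-\mu\cdot\lambda\}$ is concave on $K$-step paths.
\end{corollary}

\begin{proof}
{\bf Step 1: Removing the quadratic term.}
Let $\Omega=\Id+\cS(Q-p_{K-1})$. Integrating $\xi'$ in \eqref{eq:X} gives $X_{K-1}=X'_{K-1}+X''_{K-1}$, where
\[
X'_{K-1}=-\tfrac12\xi\cdot\Omega^{-1}\xi,\qquad X''_{K-1}=\log\sum_ae^{\tilde\lambda(a)+z\cdot F(a)+\xi\cdot\Omega^{-1}W(a)} .
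\]
Here $\tilde\lambda-\lambda$ is affine in $q$, so using $\tilde\lambda$ as the variable changes the infimum by an affine function of $q$.

Let $\zeta_l=\xi_0+\dots+\xi_l$. The recursion \eqref{eq:rec} started from $X'_{K-1}$ produces functions $X'_l$, each a constant plus a nonpositive quadratic form in $\zeta_l$. The differences $X_l-X'_l$ obey \eqref{eq:rec} with the law of $\xi_l$ tilted by $e^{m_l(X'_l-X'_{l-1})}$. Under these tilts $\zeta_l$ is a linear function of $\zeta_{l-1}$ plus an independent centered Gaussian vector. Thus $\xi$ is again a sum of independent centered Gaussian vectors, one for each level, whose covariances do not depend on $q$. By (B1), up to an additive constant,
\begin{equation}\label{eq:lin}
\psi=\E\log\sum_{\alpha,a}v_\alpha\,e^{\tilde\lambda(a)+z(\alpha)\cdot F(a)+\tilde\xi(\alpha)\cdot\Omega^{-1}W(a)},
\end{equation}
where $\tilde\xi$ is a Gaussian field on the tree whose law does not depend on $q$.

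{\bf Step 2: Passing to a finite tree.}
Before normalization, $v_\alpha$ is the product of the weights of the edges leading to $\alpha$. The edges from a vertex of depth $l-1$ have weights $t_j^{-1/m_l}$, where $t_1<t_2<\cdots$ is a unit Poisson process attached to that vertex. Keep the first $k$ edges at each vertex, and replace their weights by $(kt_j/t_{k+1})^{-1/m_l}$. The maximum of $|\log(t_{k+1}/k)|$ over the polynomially many remaining vertices tends to $0$ in $L^1$. By monotone convergence, the resulting function of $\tilde\lambda$ converges as $k\to\infty$ to \eqref{eq:lin} plus a constant. These functions are $1$-Lipschitz in the sup norm and differ from $\max\tilde\lambda$ by a bounded amount. So the infima converge too.

Now relabel the children of each vertex at random. The ratios $t_j/t_{k+1}$ become i.i.d.\ uniform variables. The logarithms of the weights are then affine functions of i.i.d.\ exponential variables, so their joint law is log-concave. We apply Proposition~\ref{prop:conc} to the states $s=(\alpha,a)$, with $\pi=\text{uniform}\otimes\mu$ and $g_s=z(\alpha)\cdot F(a)$. The vector $Y$ is the sum of the log-weights and of the $\tilde\xi$ term. The covariance of $g$ is linear in $q$. By convexity and invariance under the automorphisms of the tree, the infimum can be restricted to vectors $\lambda_{(\alpha,a)}$ that depend only on $a$. Hence the infimum on the finite tree is concave in $q$, and so is its limit.
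\end{proof}

\subsection{The upper bound in Theorem \ref{thm:static}}\label{sec:up}

The idea of optimizing over the perturbation parameters in this proof is Mourrat's \cite{Mo1,Mo2}. Fix a path $p\preceq Q=Q(\mu)$ with $\Sigma_p:=\sup_q\cF(\mu,p,q)<\infty$, an integer $K$ and $\varepsilon>0$. Constants denoted by $C$ do not depend on $K,\varepsilon,q$ or $M$.

For each site $i$ take independent copies $\xi_i(\alpha),z_i(\alpha),\xi'_i$ of the fields defining $\psi(Q,p^K,q,\cdot)$, where $q$ is a $K$-step path. For $t\in[0,1]$ let
\[
r_i=W(\tau_i)-\sqrt{t/M}\sum_j\Gamma_{ij}F(\tau_j)-\sqrt{1-t}\,\big(\xi_i(\alpha)+\xi'_i\big).
\]
Let $h_j(\tau,\alpha)$ be the Gaussian fields of (B3) for the block diagonal overlap $R^F_{12}\oplus(\alpha^1\wedge\alpha^2)/K$. They have independent increments along the tree. With $s=M^{3/4}$ and $x\in[1,3]^\N$, set
\begin{gather*}
\cH=\sum_i\Big(-\tfrac12|r_i|^2+z_i(\alpha)\cdot F(\tau_i)-\tfrac12F(\tau_i)\cdot q_{K-1}F(\tau_i)\Big)+\sqrt s\sum_{j\ge1}x_jh_j(\tau,\alpha),\\
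Z=\sum_\alpha v_\alpha\sum_{\mu_\tau=\mu_M}\E_{\xi'}e^{\cH},\qquad P(t,q,x)=M^{-1}\E\log Z,\\
G(t)=\max_{q,x}\Big\{P(t,q,x)+\frac12\int(p^K-\varepsilon\Id)\cdot q-\frac{6s}M\sum_j2^{-j}(x_j-2)^2\Big\}.
\end{gather*}

{\bf Step 1: The endpoints.}
Since $R^F_{11}=Q(\mu_M)\to Q$, Gaussian integration by parts and \eqref{eq:mom} give
\begin{equation}\label{eq:dt}
\partial_tP=-\tfrac12\E\big\langle\cS^*(R^r_{12})\cdot(R^F_{12}-p^K_{\alpha^1\wedge\alpha^2})\big\rangle+o(1),\qquad|\partial_tP|\le C,
\end{equation}
uniformly in $(t,q,x)$. The fields $h_j$ change $P$ by $O(s/M)$. At $t=0$, without these fields, we bound the indicator of $\mu_\tau=\mu_M$ by $e^{M(\mu_\tau-\mu_M)\cdot\lambda}$, and the recursion \eqref{eq:rec} becomes additive over the sites. Thus $P(0,q,x)\le\psi(Q,p^K,q,\lambda)-\mu_M\cdot\lambda+o(1)$ for all $\lambda$. As $\int p^K\cdot q=\int p\cdot q$, Lemma~\ref{lem:psi} yields
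\[
P(0,q,x)+\tfrac12\textstyle\int p^K\cdot q\le\Sigma_p+C\|p-p^K\|+o(1)(1+\|q\|).
\]
Together with \eqref{eq:dt} and the term $-\frac\varepsilon2\int\tr q$, this shows that the maximum defining $G(t)$ is attained, with $q$ bounded uniformly in $t$ and in large $M$. It also bounds $G(0)$. Choosing $q=0$ at $t=1$, we get
\begin{equation}\label{eq:ends}
G(0)\le\Sigma_p+C\|p-p^K\|+o(1),\qquad G(1)\ge M^{-1}\E\log Z_M(\mu_M)-o(1).
\end{equation}

{\bf Step 2: The overlap at a maximizer.}
Let $\bar p_l$ and $\bar r_l$ be the conditional means of $R^F_{12}$ and $R^r_{12}$ under $\E\langle\cdot\rangle$ given $\alpha^1\wedge\alpha^2=l$. By (B1) they define $K$-step paths. We claim that at a maximizer, uniformly in $t$,
\begin{equation}\label{eq:sync}
\E\big\langle|R^F_{12}-\bar p_{\alpha^1\wedge\alpha^2}|^2\big\rangle\le C/K+o(1).
\end{equation}
Integration by parts gives $|\partial_{x_j}\E\log Z|\le6s2^{-j}$, so $|x_j-2|\le\frac12$ at a maximizer. Fix $j$. Let $\theta(y)$ be $\log Z$ with $x_j$ replaced by $x_j+y$, and let $\bar\theta=\E\theta$. By convexity and maximality,
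\[
0\le\bar\theta(y)-\bar\theta(0)-y\bar\theta'(0)\le6sy^2\qquad(|y|\le\tfrac12).
\]
In particular $\E\langle(h_j-\langle h_j\rangle)^2\rangle\le12$. Also $\operatorname{Var}\theta(y)=O(M)$. Indeed, by (B1) the conditional variance given the variables at the root of the tree (which include the $\Gamma_{ij}$) is bounded. The conditional mean has variance $O(M)$ by the Gaussian Poincar\'e inequality and \eqref{eq:mom}. Bounding the derivative of the convex function $\theta$ by difference quotients with $y=\pm M^{-1/8}$, we find
\[
\E|\theta'(0)-\bar\theta'(0)|=O(M^{5/8})=o(s).
\]
Hence $\E\langle|h_j-\E\langle h_j\rangle|\rangle=o(\sqrt s)$ for every $j$.

By (B3), in any limit along a sequence of maximizers, $R^F_{12}$ and $\alpha^1\wedge\alpha^2$ are nondecreasing functions of one real variable. On the $K$ events $\{\alpha^1\wedge\alpha^2=l\}$, the matrix $R^F_{12}$ therefore ranges over sets whose diameters add up to at most $\tr Q$. Each of these events has probability $1/K$, and \eqref{eq:sync} follows.

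{\bf Step 3: The derivative of $G$.}
The function $G$ is Lipschitz. Where it is differentiable, $G'(t)$ equals $\partial_tP$ at a maximizer. At this maximizer we may move $q$ in the direction of the path $\cS^*(\bar r)$, which gives
\[
\int(p^K-\varepsilon\Id-\bar p)\cdot\cS^*(\bar r)\le0 .
\]
By \eqref{eq:dt}, \eqref{eq:sync} and \eqref{eq:mom},
\[
G'(t)\le-\tfrac12\int\cS^*(\bar r)\cdot(\bar p-p^K)+CK^{-1/2}+o(1)\le C(\varepsilon+K^{-1/2})+o(1).
\]
We integrate, use \eqref{eq:ends}, and let $M\to\infty$, then $\varepsilon\to0$ and $K\to\infty$. Optimizing over $p$ gives $\limsup M^{-1}\E\log Z_M(\mu_M)\le\Sigma(\mu)$.

\subsection{The lower bound in Theorem \ref{thm:static}}\label{sec:low}

We use the cavity scheme of Aizenman, Sims and Starr \cite{ASS} and, as in \cite{CM}, derive a critical point equation from the symmetry between sites. In this section the limit of $\mu_M$ is called $\mu_0$. Fix $\eta>0$ and let
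\[
\Psi(\mu)=-\kappa|\mu-\mu_0|^2,\qquad\mathcal U=\{\mu:\Psi(\mu)\ge-\eta\}.
\]
For large $\kappa$ we have $\mathcal U\subset\mathcal P_+(\A)$. Moreover, by Lemma~\ref{lem:types}, on $\{\Xi\le C_0\}$ and for large $M$,
\begin{equation}\label{eq:pen}
\log\sum_\tau e^{M\Psi(\mu_\tau)+\cH_M(\tau)}\le\log Z_M(\mu_M)+\eta M,
\end{equation}
and the types outside $\mathcal U$ carry a fraction at most $e^{-\eta M/4}$ of this sum. Fix such a $\kappa$.

{\bf Step 1: A perturbation that involves the residuals.}
Choose $C_1$ such that $|r(\tau)|\le C_1\sqrt M$ on $\{\Xi\le C_0\}$. Define $\hat r(\tau)$ by truncating each coordinate of $r(\tau)\in\R^{dM}$ at $\pm M^{1/8}$, and then projecting on the ball of radius $C_1\sqrt M$. Let $u_i=(F(\tau_i),\hat r_i(\tau))\in\R^{2d}$. Let $R_{12}$ be the overlap of these vectors, and $h_j$ the corresponding fields of (B3). Put $O(\tau)=(\mu_\tau,R_{11})$ and $s=M^{1/8}$. We use the Hamiltonian
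\begin{equation}\label{eq:pert}
M\Psi(\mu_\tau)+\cH_M(\tau)+\sqrt s\sum_jx_jh_j(\tau)+s\,y\cdot O(\tau),
\end{equation}
where the coordinates of $x$ and $y$ are independent and uniform on $[1,3]$. Let $A_M$ be its expected log-partition function. The last two terms change $A_M$ by $O(s)$.

We call \emph{base system} the system \eqref{eq:pert} with $M^{-1/2}$ replaced by $(M+2)^{-1/2}$ in the definition of $r_i$. The system of size $M+2$ is obtained from it by adding two sites. The system of size $M$ is obtained, in law, by adding $(2/(M(M+2)))^{1/2}\Gamma'_{ij}$ to its weights, with new independent copies $\Gamma'_{ij}$.

In both cases the vector of the first $M$ residuals changes by at most $C\Xi'$, where $\Xi'\ge1$ bounds the norms of the normalized matrices involved. The two new truncated residuals are $O(M^{1/8})$. So $R_{12}$ and $O$ change by $O(\Xi'M^{-3/8})$, uniformly in the configurations. The mean and covariance of the perturbation then change by $O(\Xi'M^{-1/4})$. By (B2), we may use the perturbation of the base system in all three systems, with an error $o(1)$ in $A_M$, in $A_{M+2}$ and in bounded Gibbs averages.

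{\bf Step 2: The cavity fields.}
From now on $\langle\cdot\rangle$ and $r$ refer to the base system. Let $\omega=((\Gamma_{ij})_{i,j\le M},x,y)$, and let $\E_\omega$ be the conditional expectation given $\omega$. Adding two sites with letters $a_1,a_2$ increases the Hamiltonian by
\[
\cH^+=\sum_{k=1,2}\Big(\lambda_\tau(a_k)+z^{(k)}(\tau)\cdot F(a_k)-\tfrac12F(a_k)\cdot\cS^*(\Id)F(a_k)-\tfrac12|W(a_k)-\xi^{(k)}(\tau)|^2\Big),
\]
where $\lambda_\tau(a)=\Psi(\mu_\tau)+\nabla\Psi(\mu_\tau)\cdot(\delta_a-\mu_\tau)$. The fields $\xi^{(k)}$ come from the new rows and the $z^{(k)}$ from the new columns. Given $\omega$, they are independent and Gaussian, with covariances $\cS(R^F_{12})$ and $\cS^*(R^r_{12})$. Adding the $\Gamma'_{ij}$ instead increases the Hamiltonian by
\[
\cH^-=g(\tau)-Q(\mu_\tau)\cdot\cS^*(\Id),
\]
where $g$ is Gaussian with covariance $2R^F_{12}\cdot\cS^*(R^r_{12})$.

On $\{\Xi\le C_0\}$ both formulas hold up to errors that tend to $0$ in $L^2$, uniformly in $\tau$. These errors are negligible by (B4), and the event $\{\Xi>C_0\}$ is negligible by \eqref{eq:norm}. Therefore
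\begin{equation}\label{eq:ass}
A_{M+2}-A_M=\E\Delta_M(\omega)+o(1),\qquad
\Delta_M=\E_\omega\log\Big\langle\sum_{a_1,a_2}e^{\cH^+}\Big\rangle-\E_\omega\log\langle e^{\cH^-}\rangle .
\end{equation}
Let $\langle\cdot\rangle_+$ be the Gibbs measure on $(\tau,a_1,a_2)$ obtained with the factor $e^{\cH^+}$, and put
\[
\chi_M=\E_\omega\Big\langle\big(F(a_1^1)F(a_1^2)^\top-R^F_{12}\big)\cdot\big(F(a_2^1)F(a_2^2)^\top-R^F_{12}\big)+(\delta_{a_1^1}-\mu_{\tau^1})\cdot(\delta_{a_2^1}-\mu_{\tau^1})\Big\rangle_+ .
\]
If $M+2$ bounded vectors sum to zero, their average inner product over distinct pairs is $O(1/M)$. The sites of the system of size $M+2$, with its own perturbation, are exchangeable. Hence
\begin{equation}\label{eq:exch}
\E\chi_M(\omega)\to0 .
\end{equation}

{\bf Step 3: Typical base systems.}
There are sets $\mathcal G_M\subset\{\Xi\le C_0\}$, of probability tending to one, such that along any sequence $\omega\in\mathcal G_M$, and for each $j$,
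\begin{equation}\label{eq:good}
\E_\omega\Big\langle\mathbf 1_{\{\mu_\tau\notin\mathcal U\}}+M^{-1}|r-\hat r|^2+\big|O-\E_\omega\langle O\rangle\big|+s^{-1/2}\big|h_j-\E_\omega\langle h_j\rangle\big|\Big\rangle\to0 .
\end{equation}
By a diagonal argument it suffices to show that each term tends to $0$ in probability.

The first term does so by the statement after \eqref{eq:pen}, since the perturbation changes any restricted log-partition function by $O(s)$ in $L^1$.

For the second term, replace $r_i$ by $0$ in the definition of the perturbation, for a given site $i$. The mean and covariance of the perturbation change by $O(M^{-1/4})$, and it no longer depends on the $i$th row of weights. By (B2) and \eqref{eq:mom}, $\E\langle|r_i|^4\rangle\le C$. So the truncation is negligible, and the projection is inactive on $\{\Xi\le C_0\}$.

For the last two terms, let $\theta$ be the log-partition function, viewed as a convex function of one coordinate of $x$ or $y$. Given $\omega$, we have $|\E_\omega\theta'|\le Cs$ and $\operatorname{Var}\theta\le Cs$ on $[0,4]$. Hence $\int_1^3\E_\omega\theta''\le Cs$. Difference quotients with step $s^{-1/4}$ give $\int_1^3\E_\omega|\theta'-\E_\omega\theta'|\le Cs^{3/4}$. These two bounds control the fluctuations under $\langle\cdot\rangle$ and those of the Gibbs mean, respectively.

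{\bf Step 4: The limit of the cavity quantities.}
Take $\omega\in\mathcal G_M$, and a subsequence along which $\E_\omega\langle O\rangle$ and the law of the overlap array converge. Let $\mu\in\mathcal U$ be the limiting type, $Q=Q(\mu)$, and $Q'$ the limit of $\cS^*(R^r_{11})$. By \eqref{eq:good} and (B3), the off-diagonal entries of the array $(R^F,\cS^*(R^r))$ are described by a pair of paths $p\preceq Q$ and $q\preceq Q'$.

By (B4), the limits of $\Delta_M$ and $\chi_M$ are obtained by computing them for a cascade with paths $(p^K,q^K)$ and letting $K\to\infty$. In this computation, the excess of the diagonal entries over the last value of the paths is integrated inside the Gibbs average. Put
\[
\lambda(a)=\Psi(\mu)+\nabla\Psi(\mu)\cdot(\delta_a-\mu)+\tfrac12F(a)\cdot\big(Q'-\cS^*(\Id)\big)F(a).
\]
For the cascade, the first term of $\Delta_M$ equals $2\psi(Q,p^K,q^K,\lambda)$. The second equals $Q\cdot(Q'-\cS^*(\Id))-\int p^K\cdot q^K$. Thus
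\begin{equation}\label{eq:Dlim}
\tfrac12\Delta_M\to\Psi(\mu)+\psi(Q,p,q,\lambda)-\mu\cdot\lambda+\tfrac12\int p\cdot q .
\end{equation}
By (B1), the two new sites are conditionally independent given $\alpha^1\wedge\alpha^2$. Let $\hat p^{(K)}$ and $\hat\mu^{(K)}$ be the quantities of Lemma~\ref{lem:psi} at $(Q,p^K,q^K,\lambda)$. We obtain
\begin{equation}\label{eq:chilim}
\chi_M\to\lim_{K\to\infty}\Big(\|\hat p^{(K)}-p^K\|^2+|\hat\mu^{(K)}-\mu|^2\Big).
\end{equation}

In particular $\liminf_M\inf_{\mathcal G_M}\chi_M\ge0$. As $\chi_M$ is bounded, \eqref{eq:exch} shows that $\chi_M\to0$ in probability. We shrink $\mathcal G_M$, keeping its probability tending to one, so that $\chi_M\to0$ uniformly on it. The right side of \eqref{eq:chilim} then vanishes for every subsequence as above.

{\bf Step 5: Use of concavity.}
By Lemma~\ref{lem:psi}(i), $\lambda$ minimizes $\lambda'\mapsto\psi(Q,p^K,q^K,\lambda')-\hat\mu^{(K)}\cdot\lambda'$. The concave function of Corollary~\ref{cor:conc}, for the vector $\hat\mu^{(K)}$, is therefore touched from above at $q^K$ by $\psi(Q,p^K,\cdot,\lambda)-\hat\mu^{(K)}\cdot\lambda$. Consequently, for every path $\tilde q$,
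\[
\inf_{\lambda'}\big\{\psi(Q,p^K,\tilde q^K,\lambda')-\hat\mu^{(K)}\cdot\lambda'\big\}
\le\psi(Q,p^K,q^K,\lambda)-\hat\mu^{(K)}\cdot\lambda-\tfrac12\int\hat p^{(K)}\cdot(\tilde q^K-q^K).
\]
Letting $K\to\infty$, with Lemma~\ref{lem:psi}(ii) and (iii), gives
\[
\cF(\mu,p,\tilde q)\le\psi(Q,p,q,\lambda)-\mu\cdot\lambda+\tfrac12\int p\cdot q .
\]
Since $\tilde q$ is arbitrary, the limit in \eqref{eq:Dlim} is at least $\Psi(\mu)+\Sigma(\mu)\ge\inf_{\mathcal U}\Sigma-\eta$. The function $\Delta_M$ is bounded on $\{\Xi\le C_0\}$, so \eqref{eq:ass} yields $\liminf A_M/M\ge\inf_{\mathcal U}\Sigma-\eta$. By \eqref{eq:pen},
\[
\liminf_MM^{-1}\E\log Z_M(\mu_M)\ge\inf_{\mathcal U}\Sigma-2\eta .
\]
Let $\kappa\to\infty$ and then $\eta\to0$. Lemma~\ref{lem:psi}(iv) completes the proof of Theorem~\ref{thm:static}. \qed

\subsection{Approximation of the network by the spin glass}\label{sec:approx}

\begin{proposition}\label{prop:lap}
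Let $\Phi$ be Lipschitz on $(\PS,D)$, and let $\Lambda_N(\Phi)=N^{-1}\log\int e^{N\Phi}d\Pi^N(J_N)$. The limit
\[
\Lambda(\Phi)=\lim_{L\to\infty}\lim_{n\to\infty}\sup_{\mu\in\mathcal P_+(\A)}\{\Phi(\iota_L\mu)-I_{L,n}(\mu)\}
\]
exists, and for each $\varepsilon>0$ we have $|\Lambda_N(\Phi)-\Lambda(\Phi)|\le\varepsilon$ with overwhelming probability.
\end{proposition}

\begin{proof}
Note that $\Phi$ is bounded, since $D$ is. Cut the ring into $M=\lfloor N/L\rfloor$ blocks of $L$ neurons and a remainder.

{\bf Step 1: Independent blocks of weights.}
Let $J'$ have i.i.d.\ $L\times L$ blocks distributed as $(LM)^{-1/2}(\mathcal J^{ij})_{0\le i,j<L}$, with zero weights for the remainder. We couple it with $J_N$. Write $J_N$ as white noise on $(\Z/N\Z)^2$ filtered by $(\tilde c_N/N)^{1/2}$. For each block of $J'$, extend the restriction of this noise to the block by fresh noise on the rest of $\Z^2$, and filter by $(\tilde c/(LM))^{1/2}$.

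Approximate $\tilde c^{1/2}$ uniformly within $\varepsilon$ by a real even trigonometric polynomial of degree $\ell$. By \eqref{eq:spec} and \eqref{eq:norm}, using it in both filters changes each matrix by at most $C\varepsilon$ in norm. After this change the two matrices agree, up to a factor $1+o(1)$, between neurons at distance more than $\ell$ from the ends of their blocks. Let $\mathsf P$ project on these interior neurons. With overwhelming probability,
\[
\|\mathsf P(J_N-J')\mathsf P\|\le C\varepsilon,\qquad\|J_N\|+\|J'\|\le C,
\]
with $C$ independent of $L$.

Let $V'$ solve \eqref{eq:net} with the weights $J'$ and the same $B$. Set $e(t)^2=N^{-1}\sum_{i\text{ interior}}\sup_{u\le t}|V^i_u-V'^i_u|^2$. As $f$ is bounded, for large $N$
\[
e(t)\le C\int_0^t\Big(e(u)+\varepsilon+\sqrt{(\ell+1)/L}\Big)du .
\]
By Gronwall's lemma and \eqref{eq:D}, replacing $J_N$ by $J'$ changes $\Lambda_N(\Phi)$ by an amount that vanishes as $N\to\infty$ and then $L\to\infty$.

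{\bf Step 2: Discrete time.}
Let $x$ be the linearly interpolated Euler scheme for $V'$, with step $\delta=T/L$. Since $\|J'\|\le C$, Gronwall's lemma gives $\sum_i\|V'^i-x^i\|_\infty^2\le C\sum_i\omega_i^2$, where
\[
\omega_i=\sqrt\delta\,(1+\|B^i\|_\infty)+\sup_{|t-u|\le\delta}|B^i_t-B^i_u|.
\]
The $\omega_i$ are i.i.d., and $\E e^{\theta\omega_i^2}\to1$ as $\delta\to0$ for every $\theta$. So the probability that $N^{-1}\sum\omega_i^2>\varepsilon^2$ decays exponentially in $N$, at a rate that tends to infinity with $L$. We may thus replace $V'$ by $x$, again with an error that vanishes as $L\to\infty$.

Let $w_I\in\R^d$ encode the $I$th block of $x$, and let $\mu_w$ be the empirical measure of $w_1,\dots,w_M$. Only windows that cross the end of a block contribute to $D(\hat\mu_N(x),\iota_L\mu_w)$, so this distance is uniformly small for large $L$ and $M$. The residuals $r_I(w)$ defined by \eqref{eq:H} are the normalized Brownian increments. The map $w\mapsto r$ is triangular in time with unit diagonal, so $w$ has density $(2\pi)^{-dM/2}e^{\cH_M(w)}$. It remains to find, for fixed $L$, the limit of $(LM)^{-1}\log Z$, where
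\[
Z=(2\pi)^{-dM/2}\int e^{M\Psi(\mu_w)+\cH_M(w)}dw,\qquad\Psi(\mu)=L\,\Phi(\iota_L\mu).
\]
Constants may now depend on $L$, and we work on $\{\Xi\le C_0\}$. We have $|\Psi(\mu_w)-\Psi(\mu_{w'})|\le CM^{-1}\sum_I|w_I-w_I'|\wedge1$.

{\bf Step 3: Bounded increments.}
Let $Z^n\le Z$ be the same integral restricted to $[-n,n)^{dM}$. We claim that for small $\varepsilon$ and $n\ge n(\varepsilon)$, with overwhelming probability,
\begin{equation}\label{eq:box}
Z\le e^{C\sqrt\varepsilon M}Z^n .
\end{equation}
Let $S(w)=\{I:w_I\notin[-n,n)^d\}$. The vector $r$ is standard Gaussian, and $|w-r|^2\le CM$. Hence, for large $C_2$ and $n$, the set $\{|r|^2\le C_2M,\ |S(w)|\le\varepsilon M\}$ carries at least half of $Z$, where $C_2$ does not depend on $\varepsilon$. Let $Z(S)$ be the contribution of the part of this set on which $S(w)=S$.

Split $\cH_M=\cH_S+\cH_{S^c}$ according to the index of $r_I$. Define $Z^\circ(S)$ as the integral of $(2\pi)^{-dM/2}e^{M\Psi+\cH_{S^c}}$ over $w_I\in[0,1)^d$ for $I\in S$ and $w_I\in[-n,n)^d$ for $I\notin S$. On the domain of $Z(S)$, moving the $w_I$, $I\in S$, anywhere in $[0,1)^d$ changes $M\Psi+\cH_{S^c}$ by at most $C\sqrt\varepsilon M$, because $F$ is bounded. By triangularity, $\int e^{\cH_S}\prod_{I\in S}dw_I=(2\pi)^{d|S|/2}$ for any values of the other coordinates. Therefore
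\[
Z(S)\le e^{C\sqrt\varepsilon M}Z^\circ(S).
\]

Let $\langle\cdot\rangle_S$ be the Gibbs measure of $Z^\circ(S)$. Jensen's inequality gives $Z^n\ge Z^\circ(S)e^{\langle\cH_S\rangle_S}$. This measure does not depend on the rows of weights indexed by $S$. So, for a small $c>0$,
\[
\E e^{-c\langle\cH_S\rangle_S}\le\E\langle e^{-c\cH_S}\rangle_S\le e^{C|S|}.
\]
Thus $\langle\cH_S\rangle_S\ge-\sqrt\varepsilon M$ outside an event of probability $e^{-c\sqrt\varepsilon M+C\varepsilon M}$. There are at most $(e/\varepsilon)^{\varepsilon M}$ sets $S$, so a union bound gives \eqref{eq:box}.

{\bf Step 4: Conclusion.}
In the box, rounding $w$ to $\A^M$ changes $r$ by $O(n^{-2}\sqrt M)$, while $|r|=O(n\sqrt M)$. Hence
\[
\frac1M\log Z^n=\frac1M\log\sum_\mu e^{M\Psi(\mu)}Z_M(\mu)-\frac d2\log(2\pi n^4)+O(1/n).
\]
By Lemma~\ref{lem:types} and Theorem~\ref{thm:static}, the first term on the right is, with overwhelming probability, arbitrarily close to $\sup_{\mathcal P_+(\A)}(\Psi+\Sigma)$. So $\Lambda_N(\Phi)$ is approximated by the deterministic numbers $\sup_\mu\{\Phi(\iota_L\mu)-I_{L,n}(\mu)\}$. The errors in Steps 3 and 4 vanish as $n\to\infty$, so these numbers form a Cauchy sequence in $n$. By Steps 1 and 2 their limits form a Cauchy sequence in $L$.
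\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)--(ii)}

Let $\Phi_{k,\nu}=-kD(\cdot,\nu)$. By Proposition~\ref{prop:lap} and the Borel--Cantelli lemma, almost surely $\Lambda_N(\Phi_{k,\nu})\to\Lambda(\Phi_{k,\nu})$ for all integers $k$ and all $\nu$ in a countable dense set. Both sides are $k$-Lipschitz in $\nu$, so this holds for all $\nu$. The monotone limit $I(\nu)=-\lim_k\Lambda(\Phi_{k,\nu})$ is the function in (ii). If $\mathcal B$ is the open ball of center $\nu$ and radius $\varepsilon$, then
\[
e^{-Nk\varepsilon}\,\Pi^N(J_N)(\mathcal B)\le e^{N\Lambda_N(\Phi_{k,\nu})}\le\Pi^N(J_N)(\mathcal B)+e^{-Nk\varepsilon}.
\]
It follows that the upper and lower limits of $N^{-1}\log\Pi^N(J_N)(\mathcal B)$ both tend to $-I(\nu)$ as $\varepsilon\to0$. This is the weak LDP \cite[Theorem 4.1.11]{DZ}.

It remains to check exponential tightness. Almost surely $\|J_N\|\le C$ for all large $N$. The trajectory $V^i$ is a fixed continuous function of $B^i$ and of $U^i_t=\int_0^t\sum_jJ_N^{ij}f(V^j_u)du$. Since $N^{-1}\sum_i\int_0^T|\dot U^i_t|^2dt\le C$, the empirical measure of the $U^i$ stays in a compact subset of $\mathcal P(\T)$. The empirical measure of the $B^i$ is exponentially tight \cite[Section 6.2]{DZ}. A subset of $\PS$ whose one-site marginals are tight is relatively compact. Hence $\Pi^N(J_N)$ is exponentially tight, the full LDP holds, and $I$ is good \cite[Lemma 1.2.18]{DZ}.

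\subsection{Proof of Theorem \ref{thm:main}(iii)}\label{sec:ann}

By Markov's inequality and the Borel--Cantelli lemma, the quenched probability of a given ball is eventually at most $N^2$ times its annealed probability. Shrinking the ball gives $H\le I$.

Assume the additional hypotheses. Let $m_u(\nu)=\int\big((v^0_T)_+/u\big)\wedge1\,d\nu(v)$, which is continuous in $\nu$. When $\|J_N\|\le C$, we have $u\,m_u(\hat\mu_N(V))\le C+\sigma N^{-1}\sum|B^i_T|$. Gaussian concentration and the lower bound of the LDP give, as $u\to\infty$,
\[
\inf_{\{m_u>1-2\varepsilon\}}I\ge\frac{(1-2\varepsilon-o(1))^2u^2}{2\sigma^2T}.
\]

Now add $\kappa u/N$ to every weight and the drift $\theta u$ to every $\sigma B^i$, where $\kappa,\theta>0$ and $T(\theta+\kappa f(0))=1$. The relative entropy of this shift is $Nu^2\big(\kappa^2/(2\tilde c_N(0,0))+\theta^2T/(2\sigma^2)\big)$. Under the shifted law,
\[
V^i_t=\theta ut+\kappa u\int_0^tN^{-1}\sum_jf(V^j_s)ds+e^i_t,
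\]
where $N^{-1}\sum\|e^i\|_\infty^2\le C$ with probability tending to one. All but a fraction $O(1/u)$ of the neurons then satisfy $\|e^i\|_\infty\le\theta\sqrt u$. Since $f\ge0$, these neurons have $V^i_t\ge0$, and so $f(V^i_t)\ge f(0)$, for $t\ge u^{-1/2}$. They therefore have $V^i_T\ge u-O(\sqrt u)$.

For large $u$, the closed set $\{m_u\ge1-\varepsilon\}$ thus has probability tending to one under the shifted law. The entropy inequality and the annealed upper bound, with the best $\kappa$ and $\theta$, give
\[
\inf_{\{m_u\ge1-\varepsilon\}}H\le\frac{u^2}{2\big(\sigma^2T+\tilde c(0,0)f(0)^2T^2\big)} .
\]
For small $\varepsilon$ and large $u$ this is smaller than the previous lower bound. So $H(\nu)<I(\nu)$ for some $\nu$. \qed

\appendix

\section{Proof of Proposition \ref{prop:conc}}\label{app:A}

We may assume $n\ge2$. Up to a constant, $\log\sum e^{x_s}$ is the expectation of $\max_s(x_s+\gamma_s)$, where the $\gamma_s$ are independent Gumbel variables. The Gumbel law is log-concave, so we absorb $\gamma$ into $Y$ and replace $\log\sum e^{x_s}$ by $\phi(x)=\max_sx_s$. As $\mathcal V$ is continuous, we may restrict to positive definite $\mathsf C$.

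Fix such a $\mathsf C$, a symmetric matrix $A$, and a minimizer $\lambda$, which exists because $\pi$ has full support. Let $\rho=e^{-U}$ be the density of $\lambda+g+Y$. It is smooth, positive and log-concave, so it decays exponentially. Put
\[
\Theta=\nabla^2U,\qquad v=A\nabla U,\qquad G=\nabla^2\phi .
\]
Since $\rho$ is a Gaussian convolution, $0\preceq\Theta\preceq\mathsf C^{-1}$, and $v$ grows at most linearly. The Hessian $G$ is the matrix-valued measure
\[
G=\sum_{s<t}(e_s-e_t)(e_s-e_t)^\top m_{st},
\]
where $m_{st}$ is $2^{-1/2}$ times the surface measure on the face $\{x_s=x_t=\phi(x)\}$.

\begin{lemma}\label{lem:hor}
For every smooth compactly supported vector field $u$ with $\operatorname{div}(\rho u)=0$,
\[
\Big(\int u\cdot Gv\,\rho\Big)^2\le\int u\cdot Gu\,\rho\ \int\tr(GA\Theta A)\,\rho .
\]
\end{lemma}

\begin{proof}
The three integrals are the limits, as $\varepsilon\to0$, of those obtained by mollifying $\phi$ at scale $\varepsilon$ and adding $\varepsilon|x|^2$. So we may assume that $G$ is a smooth Hessian, bounded above and below by positive multiples of $\Id$. We use $G$ as a Riemannian metric and $\rho\,dx$ as the measure, and we sum over repeated indices.

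{\bf Step 1: A Bochner inequality.}
Let $\delta_i=-\partial_i+\partial_iU$ be the adjoint of $\partial_i$, so that $\partial_i\delta_k=\delta_k\partial_i+\Theta_{ik}$. We identify an antisymmetric tensor field $\beta^{ij}$ with the $2$-form $\omega_{ab}=G_{ai}G_{bj}\beta^{ij}$. Then $d^*\omega$ corresponds to the vector field $(\delta\beta)^j=\delta_i\beta^{ij}$.

The tensor $\partial_kG_{ij}$ is totally symmetric, so it vanishes when two of its indices are contracted with an antisymmetric tensor. For smooth compactly supported $\beta$, two integrations by parts therefore give
\[
\int G_{jl}\,\delta_i\beta^{ij}\,\delta_k\beta^{kl}\,\rho
=\int G_{jl}\,\beta^{ij}\,\partial_i\delta_k\beta^{kl}\,\rho
=\int\Theta_{ik}G_{jl}\beta^{ij}\beta^{kl}\rho+\int G_{jl}\,\partial_k\beta^{ij}\,\partial_i\beta^{kl}\rho .
\]
By the same symmetry, the derivatives of $G$ cancel in $d\omega$. Its components are the cyclic sums, over $a,b,c$, of $G_{ai}G_{bj}\partial_c\beta^{ij}$. At a given point, choose linear coordinates in which $G=\Id$, and put $t_{kij}=\partial_k\beta^{ij}$. Then $|d\omega|^2=\frac12|t|^2+t_{kij}t_{ijk}$, while $G_{jl}\partial_k\beta^{ij}\partial_i\beta^{kl}=-t_{kij}t_{ijk}\ge-|d\omega|^2$. Hence
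\begin{equation}\label{eq:boch}
\int\big|\Theta^{1/2}\beta G^{1/2}\big|^2\rho\le\int\delta\beta\cdot G\delta\beta\,\rho+\int|d\omega|^2\rho ,
\end{equation}
with the Frobenius norm on the left. This is the real counterpart of the Bochner--Kodaira--Nakano inequality \cite[Chapters VII and VIII]{De}.

{\bf Step 2: A closed potential for $u$.}
By the Poincar\'e lemma with compact supports, $u=\delta\beta_0$ for some smooth compactly supported $\beta_0$. Project the corresponding $2$-form orthogonally on the space of closed $L^2$ forms. The part removed is orthogonal to the differentials of test forms. So the projection $(\beta,\omega)$ satisfies $\delta\beta=u$ and $d\omega=0$, and it is smooth by ellipticity of $d+d^*$.

Apply \eqref{eq:boch} to $\zeta_R\beta$, where $\zeta_R\uparrow1$ are cutoff functions with $|\nabla\zeta_R|\le1/R$. As $\beta\in L^2(\rho)$, we obtain
\[
\int\big|\Theta^{1/2}\beta G^{1/2}\big|^2\rho\le\int u\cdot Gu\,\rho .
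\]
The same cutoffs justify the integration by parts
\[
\int u\cdot Gv\,\rho=\int\beta^{ij}\partial_i(G_{jk}v^k)\,\rho=\int\tr(\beta GA\Theta)\,\rho .
\]
The last integrand is at most $|\Theta^{1/2}\beta G^{1/2}|\,|G^{1/2}A\Theta^{1/2}|$ in absolute value. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

We return to $\phi=\max$. Let $\mathfrak H=\bigoplus_{s<t}L^2(\rho\,m_{st})$. For a continuous vector field $u$ of at most linear growth, let $[u]\in\mathfrak H$ have components $u^s-u^t$. Then $\int u\cdot Gu'\rho=([u],[u'])_{\mathfrak H}$.

Suppose that $k\in\mathfrak H$ is orthogonal to $[u]$ for every $u$ as in the lemma. The vector measure $\sum_{s<t}(e_s-e_t)k_{st}m_{st}$ then annihilates all smooth compactly supported divergence-free fields. By de Rham's theorem it is the gradient of a function, locally of bounded variation. This function equals a constant $c_s$ on each convex cell $\{x_s>\max_{t\ne s}x_t\}$, so it is $c\cdot\nabla\phi$. Its gradient is $Gc$, and therefore $k=[c]$ for a constant vector $c$.

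Choose $c\in\R^n$ such that $[v+c]$ is orthogonal to $[c']$ for all constant $c'$. By the previous paragraph, $[v+c]$ is a limit of elements $[u]$ with $u$ as in the lemma. Passing to the limit in the lemma gives
\begin{equation}\label{eq:key}
\int(v+c)\cdot G(v+c)\,\rho\le\int\tr(GA\Theta A)\,\rho .
\end{equation}

Let $\Phi(t)$ be the value of $\E\phi(\lambda+g+Y)-\pi\cdot\lambda$ at the parameters $(\mathsf C+2tA,\lambda+tc)$. The heat equation gives $\Phi''(0)=\int\rho\,(A\cdot\nabla^2+c\cdot\nabla)^2\phi$ in the sense of distributions. We leave two derivatives on $\phi$ and move the others to $\rho$. Using $\nabla\rho=-\rho\nabla U$ and $\nabla^2\rho=\rho(\nabla U\nabla U^\top-\Theta)$, we find
\begin{align*}
\Phi''(0)&=\int(AGA)\cdot\nabla^2\rho-2\int c\cdot GA\nabla\rho+\int c\cdot Gc\,\rho\\
&=\int(v+c)\cdot G(v+c)\,\rho-\int\tr(GA\Theta A)\,\rho\ \le\ 0
\end{align*}
by \eqref{eq:key}. Now $\mathcal V(\mathsf C+2tA)\le\Phi(t)$, with equality at $t=0$. On any segment, the continuous function $\mathcal V$ is thus touched from above at each point by a smooth function with nonpositive second derivative at that point. Such a function is concave. \qed

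\section{Cascades and overlaps}\label{app:B}

\paragraph{(B1) Ruelle cascades} (\cite[Chapters 2 and 4]{Pa}, \cite{PT}).
Let $(v_\alpha)_{\alpha\in\N^{K-1}}$ be the Ruelle probability cascade with parameters $m_l=l/K$. Let $\alpha\wedge\alpha'\in\{0,\dots,K-1\}$ be the depth of the last common ancestor. Attach independent marks to the vertices, identically distributed at each depth. Let $X_{K-1}(\alpha)$ be a function of the marks on the branch from the root to $\alpha$. Define $X_l$ by \eqref{eq:rec}, where $\E_l$ integrates the mark of depth $l$, and assume these quantities are finite.

Given the mark of the root, $\log\sum v_\alpha e^{X_{K-1}(\alpha)}$ has mean $X_0$, and its variance is bounded by a constant depending only on $K$. Let $\hat\E$ be the expectation for the marks of one branch tilted by $\prod_le^{m_l(X_l-X_{l-1})}$. For a function $Y$ of these marks, let $Y_l$ be its conditional $\hat\E$-mean given the marks up to depth $l$. For the Gibbs measure proportional to $v_\alpha e^{X_{K-1}(\alpha)}$,
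\[
\E\langle Y(\alpha)\rangle=\hat\E Y,\qquad\E\big\langle Y(\alpha^1)Y'(\alpha^2)\mathbf 1_{\{\alpha^1\wedge\alpha^2=l\}}\big\rangle=K^{-1}\hat\E\,Y_lY'_l .
\]
We use three consequences. First, $\alpha^1\wedge\alpha^2$ is uniform. Second, for vector-valued $Y$ the matrices $\hat\E Y_lY_l^\top$ increase with $l$, since $(Y_l)$ is a martingale. Third, if $X_{K-1}$ is a sum of functions of independent families of marks, these families remain independent under $\hat\E$.

\paragraph{(B2) Gaussian comparison.}
Add to a Hamiltonian one of two independent Gaussian fields whose means and covariances differ uniformly by at most $\varepsilon$. The two values of $\E\log Z$ differ by at most $2\varepsilon$. For a nonnegative function $\varphi$ of $k$ samples, the two values of $\E\langle\varphi\rangle$ differ by a factor at most $e^{C_k\varepsilon}$. Both facts follow from Gaussian interpolation and integration by parts \cite[Chapter 1]{Pa}.

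\paragraph{(B3) Synchronization.}
Let $R_{12}$ be a uniformly bounded matrix of inner products between finitely many vectors attached to each of two configurations. Enumerate as $(\kappa_j)$ the functions $R\mapsto\prod_{i=1}^me_i\cdot R^{\circ k}e_i$, where $k,m\ge1$, the $e_i$ are rational vectors, and $R^{\circ k}$ is the entrywise power. Multiply them by positive constants so that $\|\kappa_j\|_{C^1}\le2^{-j}$ on a ball containing all overlaps. Let $h_j$ be independent centered Gaussian fields with covariances $\kappa_j(R_{12})$.

Consider a sequence of Hamiltonians containing the term $\sqrt s\sum x_jh_j$, with $x_j\in[1,3]$. Suppose that $R_{11}$ converges in probability to a constant, and that $\E\langle|h_j-\E\langle h_j\rangle|\rangle=o(\sqrt s)$ for each $j$. Integration by parts shows that every limit of the array $(R_{kk'})$ satisfies the Ghirlanda--Guerra identities for all the $\kappa_j$.

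By Panchenko's synchronization theorem \cite{Pa1,Pa2}, the off-diagonal entries of such a limit are symmetric and positive semidefinite, and are a nondecreasing Lipschitz function of their trace. The array of traces is ultrametric and its law is determined by that of one entry \cite[Chapter 2]{Pa}. Consequently there is a path $\varpi\preceq R_{11}$ such that $(R_{kk'})_{k\ne k'}$ is the limit in law, as $K\to\infty$, of $(\varpi^K_{\alpha^k\wedge\alpha^{k'}})_{k\ne k'}$, where the $\alpha^k$ are sampled from the cascade of (B1).

\paragraph{(B4) Continuity of cavity quantities} (\cite[Chapter 1]{Pa}, \cite{CM}).
Let $u>0$ be a continuous function of finitely many Gaussian fields, independent of the Gibbs measure, whose covariances are continuous functions of bounded overlaps. Suppose that $\E u^2$ and $\E(\log u)^2$ are bounded uniformly over the configurations. Let $\varphi$ be a bounded continuous function of the fields and the overlaps of two samples. Then
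\[
\E\log\langle u\rangle\qquad\text{and}\qquad\E\big[\langle\varphi\,u^1u^2\rangle/\langle u\rangle^2\big]
\]
are continuous functions of the law of the overlap array.

Indeed, $\langle\log u\rangle\le\log\langle u\rangle\le\langle u\rangle$ gives uniform integrability, so $u$ can be truncated to a compact subinterval of $(0,\infty)$. On this interval $\log x$ and $x^{-2}$ are uniform limits of polynomials, and each monomial involves finitely many samples. The same argument shows that a change of $u$ which preserves the moment bounds, and tends to $0$ in probability uniformly over the configurations, does not affect the limits.

\begin{thebibliography}{99}\small
\bibitem{ASS} M. Aizenman, R. Sims and S. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68, 2003.
\bibitem{Hop} A. Ali, J. Boursier, H.-B. Chen, F.-H. Ho, V. Issa and J.-C. Mourrat. Free energy of the Hopfield model. arXiv:2611.03306, 2026.
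\bibitem{BAG} G. Ben Arous and A. Guionnet. Large deviations for Langevin spin glass dynamics. \emph{Probab. Theory Related Fields} 102, 1995.
\bibitem{CT} T. Cabana and J. Touboul. Large deviations, dynamics and phase transitions in large stochastic heterogeneous neural networks. arXiv:1302.6951, 2013.
\bibitem{CIM} H.-B. Chen, V. Issa and J.-C. Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. Preprint, 2025.
\bibitem{CM} H.-B. Chen and J.-C. Mourrat. On the free energy of vector spin glasses with nonconvex interactions. \emph{Probab. Math. Phys.} 6, 2025.
\bibitem{De} J.-P. Demailly. \emph{Complex Analytic and Differential Geometry}. Online book, 2012.
\bibitem{DLZ} A. Dembo, E. Lubetzky and O. Zeitouni. Universality for Langevin-like spin glass dynamics. \emph{Ann. Appl. Probab.} 31, 2021.
\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, 1998.
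\bibitem{FMT} O. Faugeras, J. MacLaurin and E. Tanr\'e. The mean-field limit of a network of Hopfield neurons with correlated synaptic weights. arXiv preprint, January 2019.
\bibitem{Gu} A. Guionnet. Averaged and quenched propagation of chaos for spin glass dynamics. \emph{Probab. Theory Related Fields} 109, 1997.
\bibitem{Ho} L. H\"ormander. $L^2$ estimates and existence theorems for the $\bar\partial$ operator. \emph{Acta Math.} 113, 1965.
\bibitem{Mo1} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem{Mo2} J.-C. Mourrat. Free energy upper bound for mean-field vector spin glasses. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.
\bibitem{MS} O. Moynot and M. Samuelides. Large deviations and mean-field theory for asymmetric random recurrent neural networks. \emph{Probab. Theory Related Fields} 123, 2002.
\bibitem{Pa} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.
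\bibitem{Pa1} D. Panchenko. Free energy in the Potts spin glass. \emph{Ann. Probab.} 46, 2018.
\bibitem{Pa2} D. Panchenko. Free energy in the mixed $p$-spin models with vector spins. \emph{Ann. Probab.} 46, 2018.
\bibitem{PT} D. Panchenko and M. Talagrand. Guerra's interpolation using Derrida--Ruelle cascades. arXiv preprint, 2007.
\bibitem{SCS} H. Sompolinsky, A. Crisanti and H.-J. Sommers. Chaos in random neural networks. \emph{Phys. Rev. Lett.} 61, 1988.
\bibitem{To} J. Touboul. Universality in randomly connected neural networks: old and new on a conjecture of Geman and Hwang. arXiv:2610.38893, 2026.
\end{thebibliography}
\end{document}
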